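\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\h}{\mathbf h}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title[Centralizer rigidity and the geometric method]{Centralizer Rigidity of Partially Hyperbolic Translations on Quotients of Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

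\begin{abstract}
Let $G$ be a simple Lie group of real rank at least two and $\Gamma$ a cocompact lattice. We show that a smooth diffeomorphism which is $C^1$-close to any partially hyperbolic translation of $G/\Gamma$ either has a centralizer which is precompact modulo its own iterates, or is $C^\infty$ conjugate to a translation. For these translations, this proves the two centralizer rigidity conjectures of Damjanovi\'c, Wilkinson, Wu and Xu. No invariant volume is assumed, and the commuting maps need not be hyperbolic or close to algebraic ones.
\end{abstract}

\maketitle

\section{Introduction}

A higher rank abelian action by translations on a homogeneous space is expected to be locally rigid: every nearby action should be conjugate to an action by translations. Vinhage and Wang \cite{VW} proved this for a large class of partially hyperbolic actions. Such a theorem assumes that every generator is perturbed only slightly.

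\emph{Centralizer rigidity} asks whether control of one generator is enough. One takes a diffeomorphism $f$ of $X=G/\Gamma$ near a single translation $L_a$ and assumes only that its centralizer
\[
\mc Z(f)=\{b\in\operatorname{Diff}^\infty(X): bf=fb\}
\]
is large. Damjanovi\'c, Wilkinson, Wu and Xu \cite{DWWX} conjectured that $f$ is then algebraic.

The known cases for simple groups \cite{W1,WW} begin by finding in $\mc Z(f)$ a second partially hyperbolic element which resembles a translation, and then appeal to local rigidity. This step requires strong assumptions on $G$, $a$ and $\mc Z(f)$. In general no such element is available. The centralizer may be discrete, and its elements may behave like unipotent translations, with no hyperbolicity beyond that of $f$.

We prove the following result, stated precisely as Theorem \ref{thm:main}.

\begin{theorem}
Let $L_a$ be any partially hyperbolic translation of a compact quotient of a simple Lie group of higher rank. If $f$ is smooth and $C^1$-close to $L_a$, then either $\mc Z(f)$ is precompact modulo the iterates of $f$, or $f$ is $C^\infty$ conjugate to a translation.
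\end{theorem}

Thus any unbounded family of symmetries forces smooth rigidity. The group $G$ need not be split, and $a$ may be singular and may have elliptic and unipotent parts.

\subsection{Outline of the paper}
Sections \ref{sec:setting}--\ref{sec:history} give the setting, the results and their background. In Section \ref{sec:geom1} we encode the stable and unstable foliations of $f$ as an action of a free product on a space of frames. The goal is to show that this action factors through the universal cover of $G$.

There are three new steps. In Section \ref{sec:geom2}, a volume argument shows that symmetries of $f$ are almost isometric in the directions in which cycles can fail to close. In Section \ref{sec:alg}, a divergent sequence of symmetries gives one half of the commutator relations of a rank two action, and a nonlinear form of Mautner's argument gives the other half. The central extension theorem of \cite{VW} then applies, and Section \ref{sec:lattice} produces a topological conjugacy. In Section \ref{sec:smooth} we prove smoothness by an argument which allows Jordan blocks and unipotent symmetries. Section \ref{sec:proofs} assembles the proofs.

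\section{The setting}\label{sec:setting}

Throughout, $G$ is a connected simple Lie group with finite center and real rank at least two, $\Gamma$ is a cocompact lattice, and $X=G/\Gamma$. Dividing both groups by $\Gamma\cap Z(G)$ does not change $X$, so we assume that this intersection is trivial. Then $\Gamma$ has trivial center. We use a right invariant metric on $G$, and write $\widetilde G$ for the universal cover.

Fix $a\in G$, and let $e^{H_0}$ be the hyperbolic part of its Jordan decomposition. The translation $L_a$ is partially hyperbolic exactly when $H_0\ne0$, which we assume. The signs of the eigenvalues of $\ad H_0$ give a splitting
\[
\mf g=\mf u^-\oplus\mf n\oplus\mf u^+ .
\]
Let $U^\pm=\exp\mf u^\pm$, and let $N$ be the centralizer of $H_0$ in $G$. It contains $a$ and has finitely many components.

Choose a Cartan decomposition of $\mf g$ and a compatible split Cartan subalgebra $\mf a\ni H_0$. Let $K_N$ be the corresponding maximal compact subgroup of $N$, and $\mf a^+$ a closed Weyl chamber for the roots of $N$. Then $N=K_N\exp(-\mf a^+)K_N$. Write $\|g\|$ for the operator norm of $\Ad g$ in the Cartan inner product, so that $\|g\|=\|g^{-1}\|$. For $H\in\mf a$ put $|H|=\log\|e^H\|$. We also use the character $\Delta(n)=\log|\det\Ad n|_{\mf u^+}|$ of $N$, which is positive at $a$.

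\begin{example}
Let $G=SL(3,\R)$ and $a=\diag(e^t,e^t,e^{-2t})$, so that $N\cong GL(2,\R)$. Theorem \ref{thm:main} applies when $f$ has just one extra symmetry, modeled on a unipotent element of $N$. For this $a$, rigidity was open even when $\mc Z(f)$ is isomorphic to all of $N$ \cite[\S1.3]{WW}.
\end{example}

\section{Statement of Main Results}

We give groups of homeomorphisms the $C^0$ topology. We say that $\mc Z(f)$ has \emph{rank one} if $\mc Z(f)=\langle f\rangle\,\mc K$ for a set $\mc K$ which is relatively compact in $\operatorname{Homeo}(X)$.

\begin{theorem}\label{thm:main}
Let $G$, $\Gamma$ and $a$ be as in Section \ref{sec:setting}. There is a $C^1$ neighborhood $\mc U$ of $L_a$ in $\operatorname{Diff}^\infty(X)$ such that every $f\in\mc U$ satisfies at least one of the following.
\begin{enumerate}
\item $\mc Z(f)$ has rank one.
\item There are $a'\in N$ near $a$ and a $C^\infty$ diffeomorphism $\psi$, $C^0$-close to the identity, with $\psi^{-1}f\psi=L_{a'}$. Moreover, $\psi$ conjugates a finite index subgroup of $\mc Z(f)$ onto the group of translations by the centralizer $Z_G(a')$.
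\end{enumerate}
\end{theorem}

Conjecture 2 of \cite{DWWX} predicts smooth rigidity when $\mc Z(f)$ has no rank one factor, where compact extensions of $\Z$ and $\R$ count as rank one. For our translations this is contained in Theorem \ref{thm:main}. Conjecture 3 predicts the same when $\mc Z(f)$ is isomorphic to the higher rank centralizer of the model. With isomorphism understood for the $C^0$ topology, it is the second part of the next result.

\begin{corollary}\label{cor:conj}
Let $f\in\mc U$. If $\mc Z(f)$ contains a discrete copy of $\Z^2$, then $f$ is $C^\infty$ conjugate to a translation. In particular, this holds if $\mc Z(L_a)$ contains a discrete $\Z^2$ and $\mc Z(f)$ is virtually isomorphic to $\mc Z(L_a)$ as a topological group.
\end{corollary}

For simple groups, the theorem also contains the local rigidity theorem of \cite{VW}, with a smooth conjugacy in all cases and with weaker closeness.

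\begin{corollary}\label{cor:local}
Let $\alpha$ be an action of $\Z^k\times\R^l$ on $X$ by translations. Suppose that two of its elements $a,b$ have hyperbolic parts with linearly independent logarithms. Let $\alpha'$ be a smooth action which is sufficiently $C^1$-close to $\alpha$ at $a$, and sufficiently $C^0$-close on a compact generating set. Then $\alpha'$ is $C^\infty$ conjugate to an action by translations.
\end{corollary}

\begin{remark}
The conjectures of \cite{DWWX} are posed for all affine $K$-systems. We do not treat products of simple groups, or groups with a radical.
\end{remark}

\section{History of the rigidity problem}\label{sec:history}

\subsection{Local rigidity}
Katok and Spatzier \cite{KS97} proved local rigidity of the standard higher rank Anosov actions, obtaining smoothness from non-stationary normal forms. For partially hyperbolic actions, Damjanovi\'c and Katok \cite{DK} introduced the geometric method, which reduces rigidity to generators and relations in $G$. Vinhage \cite{V} brought in free products and the theorem of Gleason and Palais. Vinhage and Wang \cite{VW} removed the genericity assumptions. Their conjugacy is H\"older in general, and smooth when all roots are detected by the action.

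\subsection{Centralizer rigidity}
The subject was initiated by Damjanovi\'c, Wilkinson and Xu \cite{DWX}. The closest results to ours are the following two. Z.~W.~Wang \cite{W1} treated generic elements of the Weyl chamber flow of a split group, for $C^2$-bounded perturbations. For simple $G$ she proved smooth rigidity when $\dim\mc Z(f)\ge2$; see \cite{W2} for twisted flows. Wang and Wilkinson \cite{WW} treated diagonal maps of $SL(n,\R)/\Gamma$, $n\ge5$. They assume that $f$ preserves volume, that $\mc Z(f)$ is virtually isomorphic to $\mc Z(L_a)$, and that $f$ and the action of $\mc Z(f)$ obey uniform regularity bounds. They ask in \cite[\S1.3]{WW} about weaker hypotheses, low rank, elliptic parts and non-split groups. Theorem \ref{thm:main} covers these cases for simple $G$.

\subsection{Borrowed ideas}
Global holonomies, and the fact that the centralizer virtually fixes center leaves, appear for diagonal maps in \cite{W1,WW}. The group $M$ of Section \ref{sec:geom2} is a version of Brin's transitivity group \cite{Br}. Limits of singular directions along a divergent sequence are used in the spirit of Zeghib \cite{Ze}. The passage from commutator relations to a Lie group action follows \cite{V,VW,SV}.

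\section{Geometric Preparatory step I: frames and words}\label{sec:geom1}

\subsection{Conventions}
The constants implicit in $O(\cdot)$, the positive constants $c$, and all H\"older exponents depend only on $G$, $\Gamma$ and $a$. In Section \ref{sec:alg} they may also depend on a direction $v$. The number $\ve>0$ is small compared with these constants, and $f$ is close to $L_a$ depending on $\ve$. Multiplicative constants $C$ may depend on $f$ and on any fixed word or point, but never on the large parameters $R,T,n$. A H\"older estimate is asserted only where its right side is small.

\subsection{The leaf conjugacy and the centralizer}
We use the following standard facts. The map $f$ is partially hyperbolic, dynamically coherent and center bunched, with foliations $\mc W^s,\mc W^c,\mc W^u$. There is a homeomorphism $\h$, $C^0$-close to the identity, which takes center leaves to orbits of $N^0$ \cite[Theorem 7.1]{HPS}. After lifting to $G$, it satisfies
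\[
\h(fx)=\beta(f,x)\h(x),\qquad \beta(f,x)\in N\text{ uniformly close to }a .
\]
The maps $\h^{\pm1}$ and the strong foliations are H\"older, with exponents independent of $f$ \cite{PSW1,PSW2}. Local stable and unstable holonomies between center leaves are uniformly $C^1$, and their derivatives vary continuously \cite[Theorem B]{PSW1}, \cite{Sa}.

Define $\beta(f^k,x)$ in the same way. All eigenvalues of $\Ad(e^{-H_0}a)$ have modulus one, so
\begin{equation}\label{eq:slow}
\|e^{-kH_0}\beta(f^k,x)\|\le Ce^{\ve|k|},\qquad \|Df^k|_{E^c}\|\le Ce^{\ve|k|}\qquad(k\in\Z).
\end{equation}
Suppose that $\h(x')=q\h(x)$ and that the forward orbits of $x,x'\in G$ stay at bounded distance. Then \eqref{eq:slow} gives $\|e^{kH_0}qe^{-kH_0}\|\le Ce^{2\ve k}$ for $k\ge0$, which forces $q\in NU^-$. Backward orbits give $q\in NU^+$ in the same way.

\begin{lemma}\label{lem:Z0}
There is a finite index subgroup $\mc Z_0\subset\mc Z(f)$, containing all elements homotopic to the identity, whose action lifts to $G$ and commutes with $\Gamma$. For $b\in\mc Z_0$ we have $\h(bx)=\beta(b,x)\h(x)$ with $\beta(b,x)\in N$.
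\end{lemma}

\begin{proof}
The kernel of $\pi_1(X)\to\Gamma$ is the center of $\pi_1(X)$, so homeomorphisms of $X$ lift to $G$. By Mostow rigidity, $\operatorname{Out}(\Gamma)$ is finite. Let $\mc Z_0$ be the kernel of $\mc Z(f)\to\operatorname{Out}(\Gamma)$. Since $\Gamma$ has trivial center, each $b\in\mc Z_0$ has a unique lift commuting with $\Gamma$, and these lifts form an action. Such a lift moves points a bounded distance. Hence the full $f$-orbits of $x$ and $bx$ stay at bounded distance, and $\h(bx)\h(x)^{-1}\in NU^-\cap NU^+=N$.
\end{proof}

Put $x_0=\h^{-1}(e)$ and
\[
\mc K_0=\{b\in\mc Z_0:|\Delta(\beta(b,x_0))|\le\max_x\Delta(\beta(f,x))\}.
\]
Since $\Delta(\beta(f,\cdot))$ is bounded below by a positive number, $\mc Z_0=\langle f\rangle\mc K_0$.

\subsection{The action of words}
Define the \emph{frame space}
\[
\Omega=\{(x,y)\in G\times G:\h(x)\in Ny\}.
\]
For $\om=(x,y)$ put $\nu(\om)=\h(x)y^{-1}\in N$ and $|\om|=\|\nu(\om)\|$. The fiber $\Omega_y$ over $y$ is identified, by the first coordinate, with a finite union of center leaves. Our base point is $\om_0=(x_0,e)$. The groups $N$, $\mc Z_0$ and $\Gamma$ act on $\Omega$, and commute with each other:
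\[
n(x,y)=(x,ny),\qquad b(x,y)=(bx,y),\qquad (x,y)\gamma=(x\gamma,y\gamma).
\]

For $x'\in\mc W^s(x)$ there is a unique $u\in U^-$ with $\h(x')\in Nu\h(x)$. The map $x'\mapsto u$ takes a local stable leaf homeomorphically onto a neighborhood of $e$ of uniform size. Applying $f$ conjugates $u$ by $\beta(f,x)$, which contracts $U^-$. So the map is a homeomorphism $\mc W^s(x)\to U^-$. We therefore obtain an action of $U^-$ on $\Omega$ by setting
\[
u(x,y)=(x',uy),\qquad\text{where }x'\in\mc W^s(x)\text{ and }\h(x')\in Nuy .
\]
The group $U^+$ acts likewise, along unstable leaves.

Let $\mc P=U^+*U^-$, and let $\pi:\mc P\to G$ be the product map. Elements of $\mc P$ are \emph{words}, with \emph{letters} in $U^\pm$. A word $\mf c$ with $\pi(\mf c)=e$ is a \emph{cycle}. The action of $\mc P$ commutes with $\mc Z_0$ and $\Gamma$, because these groups preserve the strong foliations. It is normalized by $N$: the map $nwn^{-1}$ is the word obtained by conjugating each letter of $w$.

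\begin{lemma}\label{lem:est}
Let $w$ be a word of length $O(1)$ whose letters have norm at most $R$, and let $|\om|\le R$.
\begin{enumerate}
\item[(a)] $\|\nu(w\om)\nu(\om)^{-1}\|\le CR^{O(\ve)}$.
\item[(b)] The map $w:\Omega_y\to\Omega_{\pi(w)y}$ is a $C^1$ diffeomorphism. Its derivative $D_\om w$ is continuous in $\om$ and the letters, and $\|(D_\om w)^{\pm1}\|\le CR^{O(\ve)}$.
\item[(c)] The point $w\om$ is H\"older in $\om$ and the letters, with constant $CR^{O(1)}$.
\item[(d)] For fixed $R$, $\nu(w\om)\nu(\om)^{-1}\to e$ uniformly as $f\to L_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one letter $u\in U^-$. Write $u\om=(x',uy)$ and $m=\nu(u\om)\nu(\om)^{-1}$. For some $k\le O(\log R)+C$, the points $f^kx$ and $f^kx'$ lie in one local stable leaf. Then $\beta(f^k,x')\,m\,\beta(f^k,x)^{-1}$ is bounded. Since $e^{H_0}$ is central in $N$, \eqref{eq:slow} gives (a).

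Near $\om$, the map $u$ is a local holonomy conjugated by $f^k$, which gives (b). The image of a point under a local holonomy is the intersection of a stable plaque and a center plaque. These meet at a definite angle and are H\"older in the data. As $f^{\pm k}$ are $CR^{O(1)}$-Lipschitz, (c) follows. Finally, (d) holds because $\h$ and the local stable leaves converge to those of $L_a$.
\end{proof}

Call $(x,y)$ and $(x',y')$ \emph{aligned} if $y'\in Ny$. For $\tau\in\R$, let $\hat a^\tau$ be the map $e^{\tau H_0}f^{\lfloor\tau\rfloor}$ of $\Omega$. It conjugates each word $w$ to $e^{\tau H_0}we^{-\tau H_0}$. By \eqref{eq:slow}, this map and its inverse multiply $|\om|$, and small distances between aligned points, by at most $Ce^{\ve|\tau|}$.

\subsection{Elementary words}
The subalgebra generated by $\mf u^\pm$ is an ideal, so it is $\mf g$. Hence there are root vectors $X_i\in\mf u^+$ and $Y_i\in\mf u^-$, $1\le i\le d$, such that the $[X_i,Y_i]$ form a basis of $\mf n$. Let $r_i,r_i'$ be their roots and put $\mu_i=r_i+r_i'$, so that $\mu_i(H_0)=0$. We order the indices so that the negative roots $\mu_i$ of $N$ come first, then the zero weights, then the positive roots.

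Write
\[
e^{sX_i}e^{Y_i}=u^-\phi_i(s)u^+,\qquad u^\pm\in U^\pm,\quad\phi_i(s)\in N,
\]
and define the word $w_i(s)=(u^-)^{-1}\cdot e^{sX_i}\cdot e^{Y_i}\cdot(u^+)^{-1}$. Then
\[
\pi(w_i(s))=\phi_i(s),\qquad w_i(0)=e,\qquad \phi_i'(0)=[X_i,Y_i].
\]
If $\mu_i=0$, we use only small $s$. If $\mu_i\ne0$, the computation takes place in a nilpotent group, so all factors are defined for all $s$ and are polynomial in $s$. Uniqueness of the decomposition gives, for $H\in\mf a$,
\begin{equation}\label{eq:scale}
e^{-H}w_i(s)e^{H}=e^{\tau H_0}\,w_i(e^{-\mu_i(H)}s)\,e^{-\tau H_0},\qquad \tau=-r_i'(H)/r_i'(H_0).
\end{equation}
We may now conjugate by $\hat a^\tau$ and apply Lemma \ref{lem:est}(c) with $R=Ce^{O(\ve)T}$. This proves the following.

\begin{lemma}\label{lem:tame}
Let $|H|=O(T)$ and $s'=e^{-\mu_i(H)}s$. On the region $|s'|,|\om|\le Ce^{O(\ve)T}$, the point $(e^{-H}w_i(s)e^H)\om$ is H\"older in $s'$ and in $\om$, among aligned points, with constant $Ce^{O(\ve)T}$. It equals $\om$ when $s'=0$.
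\end{lemma}

For $s\in\R^d$ put $\mathbf w(s)=w_1(s_1)\cdots w_d(s_d)$ and $\Phi(s)=\pi(\mathbf w(s))$. Fix a small closed ball $N_1$ about $e$ in $N$, invariant under conjugation by $K_N$, such that $\Phi^{-1}$ is defined and smooth on a neighborhood of $N_1$.

For $v\in\mf a$, let $\Phi_v$ be the subproduct of $\Phi$ over the indices with $\mu_i(v)>0$. It is a polynomial diffeomorphism onto the unipotent group
\[
N_v^+=\exp\bigoplus_{\mu(v)>0}\mf n_\mu,
\]
with polynomial inverse, because it is triangular in exponential coordinates. For $q\in N_v^+$, let $\sigma_v(q)$ be the corresponding product of the words $w_i(s_i)$, so that $\pi(\sigma_v(q))=q$.

\begin{lemma}\label{lem:access}
There is $\rho_0>0$ with the following property. If $\om=(x,y)$ and $|\om|=1$, then the first coordinates of the points $\mathbf w(\Phi^{-1}n)\om$, $n\in N_1$, cover the $\rho_0$-ball about $x$ in its center leaf.

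Also, $\Omega=N\mc P\om$ for every $\om$, and $\Omega=N\mc P_0\om_0\Gamma$ for a compact family $\mc P_0\ni e$ of words of length $O(1)$.
\end{lemma}

\begin{proof}
Read through $\h$, the first map is $C^0$-close to $n\mapsto\nu(\om)n\nu(\om)^{-1}\h(x)$, by Lemma \ref{lem:est}(d). So it covers a fixed ball, by degree theory. In the same way, the words $u^+u^-\mathbf w(s)$ reach a ball of fixed size in $G$. Concatenating such words, and using compactness of $X$, gives the remaining claims.
\end{proof}

\section{Geometric Preparatory step II: neutrality of the centralizer}\label{sec:geom2}

We expect elements of $\mc Z_0$ to expand some center directions, since $N$ is in general non-abelian. Here we show that they are almost isometric in the directions in which cycles move points.

\subsection{The foliation $F$}
Let $M\subset N$ be the stabilizer of the set $\mc P\om_0\Gamma$. Let $\mc A\subset\operatorname{End}(\mf g)$ be the linear span of $\Ad M$, which is an algebra. Define
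\[
\widehat M=\{n\in N:\Ad n\in\mc A\},\qquad B=\widehat M\mc P\om_0\Gamma=\widehat M\mc P_0\om_0\Gamma .
\]
Then $\widehat M$ is a closed subgroup, and $B$ is closed and invariant under $\mc P$ and $\Gamma$. The points of $B$ with a given first coordinate form one $\widehat M$-orbit. So the sets $nB$, $n\in N/\widehat M$, partition $\Omega$.

Each $b\in\mc Z_0$ permutes these sets. Indeed, $b\mc P\om_0\Gamma=n\mc P\om_0\Gamma$ for some $n\in N$. Comparing stabilizers shows that $n$ normalizes $M$, hence $\widehat M$, and so $bB=nB$.

If $(x,y)\in nB$, put
\[
F(x)=\{x':(x',y)\in nB\}.
\]
This closed set does not depend on $y$. The partition $F$ is invariant under $\mc Z_0$, $\Gamma$ and the maps of Lemma \ref{lem:est}(b). A cycle moves $x$ within $F(x)$.

Let $x'\in F(x)$. By Lemma \ref{lem:access}, $(x',y)=n'w(x,y)$ for some $n'\in N$ and $w\in\mc P$. The map $n'w$ is a $C^1$ diffeomorphism of $\Omega_y$ which preserves $F(x)$. A locally compact set which is homogeneous under ambient $C^1$ diffeomorphisms is a $C^1$ submanifold \cite{RSS}. Hence so is $F(x)$.

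Let $E=TF$. The graph of $E$ over $X$ is the image of the compact family $\mc P_0$ under $w\mapsto D_{\om_0}w(E_{x_0})$, so $E$ is continuous. Consequently the leaves of $F$ have plaques of uniform size, which are $C^1$ graphs of small slope over balls in $E_x$. A connected subset of a leaf which has small diameter lies in one plaque.

\begin{lemma}\label{lem:M}
Let $b\in\mc Z_0$, $\beta=\beta(b,x_0)$ and $\|\beta\|=e^T$. Then
\[
\|\Ad\beta\circ Y\circ\Ad\beta^{-1}\|\le Ce^{O(\ve)T}\|Y\|\qquad\text{for all }Y\in\mc A .
\]
\end{lemma}

\begin{proof}
We first show that $M$ is generated by elements $m$ with $m\om_0\in w\om_0\Gamma$ for some word $w$ of length $O(1)$. Given $m\om_0\in u_k\cdots u_1\om_0\Gamma$, write
\[
u_j\cdots u_1\om_0\in n_jw_j\om_0\Gamma,\qquad w_j\in\mc P_0,
\]
with $n_0=e$, $n_k=m$ and $w_0=w_k=e$. Each $n_j^{-1}n_{j+1}$ has the required form, and their product is $m$.

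For such a generator we have $mb\om_0\in wb\om_0\Gamma$. Since $\nu(b\om_0)=\beta$ and $\nu(mb\om_0)=\beta m^{-1}$, Lemma \ref{lem:est}(a) gives $\|\beta m\beta^{-1}\|\le Ce^{O(\ve)T}$. Finally, $\mc A$ has a basis consisting of products of at most $(\dim\mf g)^2$ of these generators and their inverses.
\end{proof}

\subsection{A covering by small sets}

\begin{lemma}\label{lem:cover}
There are $L_0=O(1)$ and a neighborhood $F_0$ of $x_0$ in $F(x_0)$ with the following property. Let $\eta\ge L_0\ve$, and let $b\in\mc Z_0$ have $T=\log\|\beta(b,x_0)\|$ large. Then $F_0$ is covered by at most $Ce^{L_0\eta T}$ compact connected sets $J\subset F(x_0)$ such that $J$ and $bJ$ have diameter at most $e^{-2\eta T}$.
\end{lemma}

\begin{proof}
Write $\beta=\beta(b,x_0)=ke^{-H}k'$ with $k,k'\in K_N$ and $H\in\mf a^+$. Put $\om=k'\om_0$ and $\om'=e^{-H}b\om$. Then $|\om|=|\om'|=1$.

For $m\in N$ near $N_1$, let $s=\Phi^{-1}(k'mk'^{-1})$, and let $p(m)$ be the first coordinate of $\mathbf w(s)\om$. Since $(p(m),m)\in B$, we have $p(m)\in F(x_0)$ if and only if $m\in\widehat M$. By Lemma \ref{lem:access}, $p(\widehat M\cap N_1)$ contains the intersection $F_0$ of $F(x_0)$ with a fixed ball. The map $p$ is H\"older with constant $C$.

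The point $bp(m)$ is the first coordinate of $(e^{-H}\mathbf w(s)e^H)\om'$. Put $s_i'=e^{-\mu_i(H)}s_i$. We claim that, for $m\in\widehat M$, the $s_i'$ are bounded and Lipschitz in $m$ with constant $Ce^{O(\ve)T}$. This is clear for zero and positive $\mu_i$. For the rest, split $\Phi=\Phi_-\Phi_0\Phi_+$ according to our ordering of the indices. Then
\[
\Phi_-(s'_-)=k^{-1}(\beta m\beta^{-1})k\cdot\big(\Phi_0(s_0')\Phi_+(s_+')\big)^{-1}.
\]
The claim follows from Lemma \ref{lem:M}, because $s'_-$ is a polynomial function of $\Ad\Phi_-(s'_-)$.

By Lemma \ref{lem:tame}, both $p$ and $bp$ are therefore $\theta$-H\"older on $\widehat M$ with constant $Ce^{O(\ve)T}$, for some uniform $\theta$. Cover $\widehat M\cap N_1$ by $Cr^{-d}$ compact connected subsets of $\widehat M$ of diameter at most $r=e^{-4\eta T/\theta}$, and take their images under $p$.
\end{proof}

\subsection{The derivative along $F$}

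\begin{proposition}\label{prop:neutral}
Let $b_n\in\mc Z_0$ satisfy $T_n=\log\|\beta(b_n,x_0)\|\to\infty$. Then for large $n$,
\[
\|Db_n^{\pm1}|_{E_x}\|\le e^{O(\ve)T_n}\qquad\text{for all }x .
\]
\end{proposition}

\begin{proof}
We drop the index $n$ from $b$ and $T$. Modulo $\Gamma$, each $x$ is the first coordinate of $w\om_0$ for some $w\in\mc P_0$. Since $b$ commutes with $w$,
\begin{equation}\label{eq:transport}
D_xb=D_{b\om_0}w\circ D_{x_0}b\circ(D_{\om_0}w)^{-1}\quad\text{on }E_x .
\end{equation}
The outer factors and their inverses have norm at most $Ce^{O(\ve)T}$. Similarly, Lemma \ref{lem:est}(a) shows that $\log\|\beta(b,x)\|=(1+O(\ve))T$ for all $x$. So $b_n^{-1}$ also satisfies the hypothesis, and it suffices to bound $D_{x_0}b|_E$.

\emph{Step 1: a gap.} Let $k=\dim E$, and fix $L=O(1)$ much larger than $L_0$ and the implicit constants above. Pass to a subsequence along which the logarithms of the singular values of $D_{x_0}b|_E$, divided by $T$, converge in $[-\infty,\infty]$. Suppose that the largest limit exceeds $(5L)^{k+1}\ve$. Then for one of the numbers $\eta=(5L)^j\ve$, $1\le j\le k$, no limit lies in $[\eta/2,2L\eta]$. By \eqref{eq:transport}, for large $n$ and all $x$, the map $D_xb|_E$ has no singular value in $[e^{\eta T},e^{L\eta T}]$, and has at least one above this gap.

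Let $E'_n(x)$ be the span of the singular directions below the gap. Let $E_n''(bx)$ be the image of its orthogonal complement. For $\xi\in E_x$ and $\xi'=Db\,\xi$,
\begin{equation}\label{eq:gap}
\dist(\xi,E_n')\le e^{-L\eta T}|\xi'|,\qquad \dist(\xi',E_n'')\le e^{\eta T}|\xi| .
\end{equation}
By \eqref{eq:transport} and \eqref{eq:gap}, the angle between $E'_n(x)$ and $D_{\om_0}w(E_n'(x_0))$ tends to zero, uniformly in $w\in\mc P_0$. The same argument for $b^{-1}$ applies to $E''_n$. So along a subsequence, $E_n'$ and $E_n''$ converge uniformly to continuous bundles $E'$ and $E''$.

\emph{Step 2: thinness.} Let $J$ be one of the sets in Lemma \ref{lem:cover}, and let $x\in J$. We show that its volume in $F(x_0)$ is at most $Ce^{-L\eta T}$.

Take plaques of small fixed radius centered at $x$ and at $bx$. On the first use orthogonal coordinates $(p,q)$, with $p$ along $E'(x)$. On the second use orthogonal coordinates $(p',q')$, with $q'$ along $E''(bx)$. Note that $\dim q'=\dim q\ge1$. Let $\mc O$ be the open set of points of the first plaque which $b$ maps into the second.

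By Step 1, throughout these plaques the bundles $E_n'$ and $E_n''$ make a small angle with the $p$ and $q'$ directions respectively. So on $\mc O$, \eqref{eq:gap} gives
\[
|\xi|\le C(|dp(\xi)|+e^{-L\eta T}|\xi'|),\qquad |\xi'|\le C(|dq'(\xi')|+e^{\eta T}|\xi|).
\]
Substituting each inequality in the other, we get
\begin{equation}\label{eq:cross}
|\xi|\le C(|dp(\xi)|+e^{-L\eta T}|dq'(\xi')|),\qquad |\xi'|\le C(|dq'(\xi')|+e^{\eta T}|dp(\xi)|).
\end{equation}

Thus $\Theta=(p,q'\circ b)$ is a local diffeomorphism on $\mc O$. By \eqref{eq:cross}, radial segments in the box
\[
\{|p|\le e^{-3\eta T/2},\ |q'|\le e^{-\eta T/2}\}
\]
lift through $\Theta$, starting at $x$, without approaching the boundary of either plaque. This defines a $C^1$ section $\Sigma$ of $\Theta$ over the box.

The set $J$ lies in $\mc O$, and $\Theta(J)$ lies in the box. The set $\{z\in J:\Sigma\Theta z=z\}$ is open and closed in $J$ and contains $x$. So $J$ lies in the image of $\Sigma$. By \eqref{eq:cross}, the Jacobian of $\Sigma$ is at most $Ce^{-L\eta T}$, which proves the volume bound.

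\emph{Step 3.} Summing over the sets $J$, we find that $F_0$ has volume at most $Ce^{(L_0-L)\eta T}$, which tends to zero. This is a contradiction.
\end{proof}

\section{Algebraic Preparatory step: trivialization of cycles}\label{sec:alg}

\begin{proposition}\label{prop:flat}
If $\beta(\mc K_0,x_0)$ is unbounded, then the action of $\mc P$ on $\Omega$ factors through the natural map $\mc P\to\widetilde G$. It defines a continuous action of $\widetilde G$.
\end{proposition}

Choose $b_n\in\mc K_0$ with
\[
\beta(b_n,x_0)=k_ne^{-H_n}k_n',\qquad H_n\in\mf a^+,\qquad T_n=|H_n|\to\infty .
\]
We may assume that $k_n'\to k'$ and that $H_n/T_n$ converges. The limit lies in the compact set
\[
\{v\in\mf a^+:|v|=1,\ \Delta(e^v)=0\},
\]
whose elements are linearly independent of $H_0$.

We fix $v$ in this set, and prove the proposition when the limit is within $\ve$ of $v$, where $\ve=\ve(v)$ is small. Finitely many such balls cover the set. So a single neighborhood of $L_a$ will work for all directions.

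\subsection{Stable cycles}
The root hyperplanes cut the line $v+\R H_0$ into finitely many open intervals. Fix a point $H=v+t_0H_0$ in each. A cycle is \emph{$v$-stable} if, for one of these $H$, it is a product of $O(1)$ factors of the following two kinds:
\begin{itemize}
\item letters $u\in U^\pm$ such that $e^{-TH}ue^{TH}\to e$ as $T\to\infty$;
\item words $w_i(s)^{\pm1}$ with $\mu_i(v)>0$.
\end{itemize}
The bound on the number of factors depends only on $\dim G$, and is chosen to accommodate the relations used below. The same definition applies to any vector in $\mf a$ independent of $H_0$.

\begin{lemma}\label{lem:contract}
Let $\mf c$ be $v$-stable, and let $\om=(x,y)$ satisfy $|\om|\le Ce^{O(\ve)T}$. Then $x$ is joined to the first coordinate of $(e^{-Tv}\mf ce^{Tv})\om$ by a curve in $F(x)$ of length at most $Ce^{-cT}$.
\end{lemma}

\begin{proof}
Conjugating by $\hat a^{-t_0T}$ costs a factor $Ce^{O(\ve)T}$, so we may replace $v$ by $H$. Let $T'\ge T$. By Lemmas \ref{lem:est} and \ref{lem:tame}, each factor of $e^{-T'H}\mf ce^{T'H}$ moves the relevant point by at most $Ce^{-cT'}$. As $T'$ runs from $T$ to $\infty$, the first coordinate of $(e^{-T'H}\mf ce^{T'H})\om$ therefore traces a path in $F(x)$ of diameter at most $Ce^{-cT}$, which ends at $x$. This path lies in one plaque.
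\end{proof}

\subsection{One half of the relations}
Let $Q\subset N$ be the parabolic subgroup of those $q$ for which $e^{-Tv}qe^{Tv}$ stays bounded as $T\to\infty$. Define
\[
\kappa(\om)=\inf\ \limsup_{n\to\infty}\frac1{T_n}\log\big|e^{-T_nv}b_nq_n\om\big|,
\]
where the infimum is over sequences $q_n\to e$ in $N$.

\begin{lemma}\label{lem:half}
There is a nonempty $\mc P$-invariant set $\Omega_v$ on which $\kappa=O(\ve)$. Every $v$-stable cycle acts trivially on $\Omega_v$.
\end{lemma}

\begin{proof}
The function $\kappa$ is invariant under $\Gamma$ and $Q$. Taking $q_n=k_n'k'^{-1}$ shows that $\kappa(k'\om_0)=O(\ve)$. Lemma \ref{lem:est}(a), applied to the word $e^{-T_nv}q_nwq_n^{-1}e^{T_nv}$, gives
\begin{equation}\label{eq:kappa}
\kappa(w\om)\le\kappa(\om)+O(\ve)
\end{equation}
whenever $w$ has length $O(1)$ and $\kappa(\om)\le1$. By Lemma \ref{lem:access}, there is thus $\kappa_1=O(\ve)$ such that every $x$ is the first coordinate of a point with $\kappa\le\kappa_1$.

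Let $3\kappa_0$ be the smallest gap between eigenvalues of $\ad v$. Suppose that $\kappa(\om)$ and $\kappa(q\om)$ are both less than $\kappa_0$. Comparing the two values of $\nu$, we find $q_n''\to q$ with
\[
\|e^{-T_nv}q_n''e^{T_nv}\|\le e^{2\kappa_0T_n}.
\]
The entries of $\Ad q_n''$ which lower the $v$-weight must then tend to zero, so $q\in Q$. It follows that $\{\kappa<\kappa_0\}=\{\kappa\le\kappa_1\}$. Call this set $\Omega_v$. By \eqref{eq:kappa} it is invariant under each letter, hence under $\mc P$.

Let $\om\in\Omega_v$ and let $\mf c$ be $v$-stable. Choose $q_n\to e$ so that $\om_n=e^{-T_nv}b_nq_n\om$ satisfies $|\om_n|\le e^{O(\ve)T_n}$. We have
\[
e^{-T_nv}b_n\,\mf cq_n\om=(e^{-T_nv}\mf ce^{T_nv})\om_n .
\]
By Lemma \ref{lem:contract}, the $b_n$-images of the first coordinates of $q_n\om$ and $\mf cq_n\om$ are joined in a leaf of $F$ by a curve of length at most $Ce^{-cT_n}$. By Proposition \ref{prop:neutral}, the preimage of this curve has length at most $Ce^{(O(\ve)-c)T_n}$. Letting $n\to\infty$ gives $\mf c\om=\om$.
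\end{proof}

\subsection{The other half}
If the $b_n$ behave like powers of a unipotent element, their inverses contract the same flag, and give nothing new. In that case we change the direction.

\begin{lemma}\label{lem:both}
There is $v_1\in\mf a$, linearly independent of $H_0$, such that all $v_1$-stable and all $(-v_1)$-stable cycles act trivially on $\Omega_v$.
\end{lemma}

\begin{proof}
Suppose first that all roots of $N$ vanish on $v$. Then $N$ centralizes $v$. Lemma \ref{lem:est}(a), applied to $\mc P_0$, gives $\|e^{T_nv}\beta(b_n,x)\|\le Ce^{O(\ve)T_n}$ for all $x$. So the same bound holds with $(b_n,v)$ replaced by $(b_n^{-1},-v)$. The last paragraph of the previous proof applies to this pair at every point, and we take $v_1=v$.

Otherwise, choose a root $\mu$ of $N$ with $\mu(v)>0$. Take an $\mf{sl}_2$-triple in $\mf n$ for $\mu$, with semisimple element $v_1\in\mf a$. Since $\mu(v_1)=2$ and $\mu(H_0)=0$, the vectors $v_1$ and $H_0$ are independent. Let $q(s)\in N_v^+$ and $\bar q(s)$ be the upper and lower unipotent one-parameter subgroups. With $\lambda=e^{\pm T}$ and $\delta=e^{-2T}$, a computation in $SL(2,\R)$ gives
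\begin{equation}\label{eq:mautner}
e^{\pm Tv_1}=\bar q\Big(-\frac\delta\lambda\Big)\,q\Big(\frac{\lambda-1}\delta\Big)\,\bar q(\delta)\,q\Big(\frac{\lambda^{-1}-1}\delta\Big).
\end{equation}
The factors $q(\cdot)$ have norm $e^{O(T)}$, and the factors $\bar q(\cdot)$ are within $Ce^{-T}$ of the identity.

Let $D(\mf c,\om)$ be the distance in the center leaf between the first coordinates of $\om$ and $\mf c\om$. Suppose that $\mf c$ is a cycle of length $O(1)$ with letters of norm at most $Ce^{O(T)}$. Suppose also that $\om\in\Omega_v$ and $|\om|\le Ce^{O(\ve)T}$. We claim that for each factor $g$ in \eqref{eq:mautner} there is $\om'\in\Omega_v$, with $|\om'|\le Ce^{O(\ve)T}$, such that
\begin{equation}\label{eq:step}
D(\mf c,\om)\le Ce^{O(\ve)T}\big(D(g\mf cg^{-1},\om')+e^{-cT}\big),
\end{equation}
provided that $D(g\mf cg^{-1},\om')\le1$.

If $g=q(s)$, take $\om'=\sigma_v(g)\om$. For every $u\in U^\pm$, the cycle $\sigma_v(g)u\sigma_v(g)^{-1}(gug^{-1})^{-1}$ is $v$-stable, for $H$ in one of the two unbounded intervals. Lemma \ref{lem:half} then gives
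\[
\sigma_v(g)\mf c\om=(g\mf cg^{-1})\om' .
\]
The word $\sigma_v(g)$ has length $O(1)$ and letters of norm at most $Ce^{O(T)}$. So \eqref{eq:step} follows from Lemma \ref{lem:est}(a),(b).

If $g=\bar q(s)$, take $\om'=\mathbf w(\Phi^{-1}g)\om$. The points $\om'$ and $g\om$ lie in the same fiber, and by Lemma \ref{lem:est}(c) their distance is at most $Ce^{-cT}$. Also $D(\mf c,\om)=D(g\mf cg^{-1},g\om)$. So \eqref{eq:step} follows from Lemma \ref{lem:est}(b) for the word $g\mf cg^{-1}$.

Now fix $\om\in\Omega_v$ and a $(\pm v_1)$-stable cycle $\mf c$. Apply \eqref{eq:step} to the four factors of $e^{\mp Tv_1}$, and then Lemma \ref{lem:contract} with $\pm v_1$ in place of $v$. We obtain $D(\mf c,\om)\le Ce^{(O(\ve)-c)T}$. Let $T\to\infty$.
\end{proof}

\subsection{Central extensions and the proof of Proposition \ref{prop:flat}}
Let $A_1=\exp(\R H_0+\R v_1)$. For each ray $\chi$ of nonzero weights of $A_1$ on $\mf g$, let $U_{[\chi]}$ be the corresponding coarse Lyapunov subgroup. Let $\mc G$ be the free product of these groups. We give it the quotient topology from the disjoint union of the finite products of its factors. This makes it a locally path-connected topological group \cite[Section 7.2]{VW}.

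Let $\mc S\subset\mc G$ be the normal subgroup generated by the commutator relations. These express $[x,y]$, for $x\in U_{[\chi]}$ and $y\in U_{[\chi']}$ with $\chi,\chi'$ not opposite, as a product of elements from the rays between $\chi$ and $\chi'$. Since $G$ is simple and $\dim A_1=2$, the group $A_1$ is genuinely higher rank in the sense of \cite{VW}. We use two known results.

\begin{theorem}[{\cite[Theorem 7.3]{VW}}]\label{thm:VW}
The map $\mc G/\mc S\to G$ is a perfect central extension.
\end{theorem}

\begin{theorem}[\cite{GP}]\label{thm:GP}
A locally path-connected topological group which admits a continuous injection into a finite dimensional metric space is a Lie group.
\end{theorem}

If $\chi(H_0)\ne0$, then $U_{[\chi]}\subset U^\pm$ acts on $\Omega_v$. The remaining coarse Lyapunov subgroups, if any, are $N^+_{\pm v_1}$. We let these act through $\sigma=\sigma_{\pm v_1}$. This is a continuous action by Lemma \ref{lem:both}, because $\sigma(q)\sigma(q')\sigma(qq')^{-1}$ is a $(\pm v_1)$-stable cycle.

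Two rays which are not opposite are both positive on some $H\in\pm v_1+\R H_0$, and so are the rays between them. Hence each commutator relation becomes a $(\pm v_1)$-stable cycle. So $\mc G/\mc S$ acts on $\Omega_v$, with the same orbits as $\mc P$.

Fix $\om\in\Omega_v$. Its stabilizer projects trivially to $G$, as one sees from the second coordinate. By Theorem \ref{thm:VW}, the stabilizer is therefore central in $\mc G/\mc S$, and so acts trivially on the orbit $\mc P\om$. Let $\overline{\mc G}$ be the quotient of $\mc G$ by the stabilizer. The orbit map injects $\overline{\mc G}$ continuously into $G\times G$. By Theorem \ref{thm:GP}, $\overline{\mc G}$ is a connected Lie group.

Its Lie algebra is a perfect central extension of $\mf g$, and so equals $\mf g$. Thus $\overline{\mc G}$ covers $G$, and $\mc P$ acts on $\mc P\om$ through $\widetilde G$. The kernel of $\mc P\to\widetilde G$ is normalized by $N$, and $\Omega=N\mc P\om$. So this kernel acts trivially on all of $\Omega$. The action of $\widetilde G$ is continuous, since the words $u^+u^-\mathbf w(s)$ give a local section. \qed

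\section{Trivialization of the lattice monodromy}\label{sec:lattice}

\begin{proposition}\label{prop:top}
Suppose that $\beta(\mc K_0,x_0)$ is unbounded. Then there are a homeomorphism $\psi$ of $X$, $C^0$-close to the identity, and a homomorphism $\iota:\mc Z_0\to N$ such that
\[
b\circ\psi=\psi\circ L_{\iota(b)}\qquad(b\in\mc Z_0).
\]
The map $\psi$ takes orbits of $U^+$ and $U^-$ onto unstable and stable leaves respectively. The element $\iota(b)$ differs from $\beta(b,x_0)$ by left and right factors close to $e$.
\end{proposition}

\begin{proof}
We use the action of Proposition \ref{prop:flat}, and write $\pi$ also for the covering $\widetilde G\to G$. By Lemma \ref{lem:est}(d), $\nu(g\om_0)$ is close to $e$ for $g$ in any prescribed compact subset of $\widetilde G$.

Let $\widetilde N$ be the identity component of $\pi^{-1}(N)$. For $n\in\widetilde N$, let $c(n)=\pi(n)^{-1}n$, where $\pi(n)\in N$ acts by changing the frame. The maps $c(n)$ preserve $\Omega_e$, commute with $\widetilde G$ and $\Gamma$, and satisfy $c(n)c(n')=c(n'n)$. On a fixed neighborhood $\mc N$ of $e$ in $\widetilde N$, the map
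\[
n\mapsto\nu(c(n)\om_0)=\nu(n\om_0)\pi(n)
\]
is close to $\pi$. This has two consequences. First, by degree theory, every point of $\Omega_e$ near $\om_0$ equals $c(n)\om_0$ for some $n$ near $e$. Second, the stabilizer of $\om_0$ meets $\mc N$ only very near $e$. As $\widetilde N$ has no small subgroups, it meets $\mc N$ only in $e$.

The finitely presented group $\widetilde\Gamma=\pi^{-1}(\Gamma)$ acts on $\Omega_e$ by $\gamma*\om=\gamma\,\om\,\pi(\gamma)^{-1}$. This action commutes with $c$. For each generator $\gamma$ we have $\gamma*\om_0=c(n_\gamma)\om_0$ with $n_\gamma$ near $e$. By the second consequence, the $n_\gamma$ satisfy the defining relations of $\widetilde\Gamma$. So they define a homomorphism $\widetilde\Gamma\to\widetilde N$ close to the trivial one.

The group $\widetilde G$ has property (T), hence so does its lattice $\widetilde\Gamma$ \cite{BHV}. Therefore $H^1(\widetilde\Gamma,\mf n)=0$ for the trivial action. By Weil's rigidity theorem \cite{We}, our homomorphism is conjugate to the trivial one, and so is trivial. Thus $\gamma\om_0=\om_0\pi(\gamma)$ for all $\gamma\in\widetilde\Gamma$.

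It follows that the orbit $B_0=\widetilde G\om_0$ is a graph $\{(\psi(g),g):g\in G\}$, where $\psi$ is continuous and commutes with $\Gamma$. By cocompactness, $\nu$ is uniformly close to $e$ on $B_0$. So $\psi$ is close to the identity.

The map $\psi$ is onto, since $\Omega=NB_0$. If $\psi(g)=\psi(g')$, then $g'=mg$ with $m\in N$ and $mB_0=B_0$. Every such $m$ is close to $e$, because $\nu(m\om_0)=m^{-1}$. These elements form a group, so $m=e$. Hence $\psi$ descends to a homeomorphism of $X$. It takes $U^\pm$-orbits to strong leaves by construction.

For $b\in\mc Z_0$, the set $bB_0$ is a $\widetilde G$-orbit. So $\iota(b)bB_0=B_0$ for a unique $\iota(b)\in N$. This says that $b\psi(g)=\psi(\iota(b)g)$. The last assertion follows because $\nu$ is close to $e$ on $B_0$.
\end{proof}

\section{Smoothness of the conjugacy}\label{sec:smooth}

We keep the hypothesis and notation of Proposition \ref{prop:top}. Put $a'=\iota(f)$, and let $S$ be the closure of $\iota(\mc Z_0)$ in $N$. It centralizes $a'$.

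\begin{lemma}\label{lem:plane}
There is a closed subgroup $A\cong\R^2$ of $N$ with a lattice $A_\Z\subset S$ which contains a positive power of $a'$.
\end{lemma}

\begin{proof}
The Zariski closure of an abelian subgroup of $\Ad G$ is abelian and has finitely many components. So a positive power of $a'$ equals $\exp Y$ for some $Y\in\mf n$ fixed by $S$. The group $S_1=S\exp(\R Y)\cap\ker\Delta$ is closed. It is not compact, because $\iota(\mc K_0)$ is unbounded while $\Delta$ is bounded on it.

A closed non-compact linear group contains an infinite discrete cyclic subgroup. Indeed, otherwise its identity component is compact, and its component group is a discrete torsion subgroup of a linear group. By Schur's theorem such a group is conjugate into a unitary group, so it is finite.

Apply this to $\Ad S_1$. We obtain $s\in S$ such that $\langle\exp Y,s\rangle$ is a discrete copy of $\Z^2$. Using the Zariski closure again, suitable powers of the two generators have commuting logarithms. These span the Lie algebra of $A$.
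\end{proof}

\subsection{Normal forms}
The bundle $E^u$ has an invariant splitting with expansion rates close to those of $L_a$. So the normal form theorem of \cite{GK}, in the form \cite[Theorem 4.6]{Ka}, applies. It provides $C^\infty$ diffeomorphisms $\mc H_x:\mc W^u(x)\to E^u_x$, continuous in $x$ in the $C^\infty$ topology, with two properties:
\begin{itemize}
\item for $b\in\mc Z(f)$, the map $\mc H_{bx}\circ b\circ\mc H_x^{-1}$ is a sub-resonance polynomial;
\item for $x'\in\mc W^u(x)$, the map $\mc H_{x'}\circ\mc H_x^{-1}$ is a sub-resonance polynomial composed with a translation.
\end{itemize}
Weight the coordinates on $E^u$ by the Lyapunov exponents of $L_a$. These maps then preserve the finite dimensional space of polynomial functions of weighted degree at most the top exponent. This space contains the linear functions.

For $x\in X$, let $V_x\subset C(U^+)$ consist of the functions
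\[
u\mapsto P\big(\mc H_{\psi x}(\psi(ux))\big),
\]
with $P$ in that space. Locally $V_x$ has a basis which depends continuously on $x$. For $z\in N$ put $(z\varphi)(u)=\varphi(z^{-1}uz)$. Then
\begin{equation}\label{eq:V}
V_{ux}=\{\varphi(\cdot\,u):\varphi\in V_x\}\quad(u\in U^+),\qquad V_{zx}=zV_x\quad(z\in S).
\end{equation}
The second identity holds first for $z\in\iota(\mc Z_0)$, and then for $z\in S$ by continuity.

The real parts of the weights of $A$ on $\mf u^+$ are nonzero, since $a'$ expands $\mf u^+$. Grouping them into rays gives coarse Lyapunov subgroups $U_\chi\subset U^+$.

\begin{proposition}\label{prop:poly}
The restrictions to $U_\chi$ of all the spaces $V_x$ lie in one finite dimensional space of polynomials.
\end{proposition}

\begin{proof}
Let $z_t$ parametrize the kernel of $\chi$ in $A$. This subgroup is not relatively compact, so it is mixing on $X$ by Moore's theorem. It acts on $U_\chi$ as a product $k_t\tau_t$ of commuting automorphisms, where $\tau_t$ is unipotent and $k_t$ lies in a torus $K$.

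Put $U_0=\{e\}$. Inductively, let $U_j/U_{j-1}$ be the group of $\tau$-fixed points in the center of $U_\chi/U_{j-1}$. These groups are connected, normal, and invariant under $A$ and $K$. They increase to $U_\chi$. We prove the statement for $U_j$ by induction on $j$.

Suppose that all $V_x|_{U_{j-1}}$ lie in a finite dimensional space $\mc R$ of polynomials. After enlarging $\mc R$, we may assume that it is invariant under translations, $A$, $K$ and $\tau_t$. By \eqref{eq:V}, each $V_x|_{U_j}$ lies in
\[
\mc E=\{\varphi\in C(U_j):\varphi(\cdot\,u)|_{U_{j-1}}\in\mc R\text{ for all }u\in U_j\}.
\]
The map $\tau_t$ preserves each coset $U_{j-1}u$. It acts there by an element of the unipotent group generated by $\tau$ and the right translations of $U_{j-1}$. Hence $\tau_t\varphi$ is polynomial in $t$ for every $\varphi\in\mc E$.

Let $D_r\subset U_j$ be the $K$-invariant closed ball of radius $r$ in exponential coordinates. Let $\mc E_r$ be the space of restrictions of $\mc E$ to $U_{j-1}D_r$, normed by the supremum over $D_{r+1}\cap U_{j-1}D_r$. Its finite dimensional subspaces form a separable metric space, under the Hausdorff distance between unit balls. The torus $K$ acts on this space continuously and isometrically. Define
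\[
\widehat V(zA_\Z,x)=\big(zV_{z^{-1}x}\big)\big|_{U_{j-1}D_r}\qquad\text{on }A/A_\Z\times X .
\]
By \eqref{eq:V}, this map is well defined. It is measurable, and equivariant for the diagonal action of $z_t$.

By Poincar\'e recurrence, almost every value $V$ of $\widehat V$ is a limit of $k_{t_n}\tau_{t_n}V$ with $t_n\to\infty$. Since $\tau_tV$ is polynomial in $t$, it converges to a $\tau$-fixed subspace. So $V$ is a $K$-translate of that subspace, and is itself $\tau$-fixed.

Thus $z_t$ acts isometrically on almost all values of $\widehat V$. The distance between $\widehat V(\vartheta,x)$ and $\widehat V(\vartheta,x')$ is then a $z_t$-invariant function on $A/A_\Z\times X\times X$. By mixing it depends only on $\vartheta$, and by separability it vanishes almost everywhere. Letting $r\to\infty$, we conclude that $V_x|_{U_j}$ equals a fixed space $V^j$ for almost every $x$. By continuity, $V_x|_{U_j}\subset V^j$ for every $x$.

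By \eqref{eq:V}, the space $V^j$ is invariant under right translations by $U_j$, and under a power $z$ of $a'$. The translations by $u$ and by $z^{-k}uz^k$ have the same eigenvalues on $V^j$, and $z^{-k}uz^k\to e$. So $U_j$ acts unipotently on $V^j$. The elements of $V^j$ are matrix coefficients of this representation, hence polynomials.
\end{proof}

\subsection{Global smoothness}

\begin{proposition}\label{prop:smooth}
The map $\psi$ is a $C^\infty$ diffeomorphism.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:poly}, the map $u\mapsto\mc H_{\psi x}(\psi(ux))$ is a polynomial of bounded degree on $U_\chi$. It depends continuously on $x$. So all derivatives of $\psi$ along the orbits of $U_\chi$ exist and are continuous on $X$. The same holds for the coarse Lyapunov subgroups of $U^-$. The Lie algebras of these groups together generate $\mf g$.

We now use the subelliptic regularity theorem of Katok and Spatzier \cite[Theorem 2.1]{KS94}. It states that a function is $C^\infty$ if it has continuous derivatives of all orders along each of finitely many smooth plane fields whose brackets, with constant ranks at each step, span the tangent bundle. Hence $\psi$ is $C^\infty$.

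Let $j=\det D\psi$. Then $j(a'x)=\Jac f(\psi x)\,j(x)$. By Sard's theorem, the open invariant set $\{j\ne0\}$ is nonempty, so it has full measure by ergodicity of $L_{a'}$. For a recurrent point $x$ of this set and $u\in U^-$, passing to the limit along return times gives
\[
j(ux)=j(x)\prod_{k\ge0}\frac{\Jac f(\psi(a'^kx))}{\Jac f(\psi(a'^kux))}.
\]
The product converges to a continuous nonvanishing function of $x$. So the identity holds for every $x$, and $\{j=0\}$ is $U^-$-invariant. It is $U^+$-invariant in the same way. Since $U^\pm$ generate $G$, it is empty.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\beta(\mc K_0,x_0)$ is bounded. Then every sequence in $\mc K_0$ has a subsequence $b_n$ for which $b_n\om_0$ converges. Since $b_nw\om_0=wb_n\om_0$ for $w\in\mc P_0$, the maps $b_n$ converge uniformly on $X$. The same identity bounds $\beta(b,x)$ uniformly for $b\in\mc K_0$ and $x\in X$. So the argument also applies to the inverses, and $\mc K_0$ is relatively compact in $\operatorname{Homeo}(X)$. As $\mc Z_0=\langle f\rangle\mc K_0$ has finite index in $\mc Z(f)$, alternative (1) holds.

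If $\beta(\mc K_0,x_0)$ is unbounded, Propositions \ref{prop:top} and \ref{prop:smooth} give a smooth conjugacy $\psi$ which turns $\mc Z_0$ into a group of translations commuting with $a'$. Conversely, for $z\in Z_G(a')$ the map $\psi L_z\psi^{-1}$ is smooth, commutes with $f$, and is homotopic to the identity. So it lies in $\mc Z_0$. This is alternative (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
Suppose that $\mc Z(f)=\langle f\rangle\mc K$ with $\mc K\ni\mathrm{id}$ relatively compact. Let $\Lambda\subset\mc Z(f)$ be a finitely generated discrete subgroup. No infinite set of iterates of $f$ is equicontinuous. So for each generator $g$ of $\Lambda$ we have $\mc Kg\subset\bigcup_{|k|\le C}f^k\mc K$. The ball of radius $n$ in $\Lambda$ therefore lies in $\bigcup_{|k|\le Cn}f^k\mc K$. By discreteness, each set $f^k\mc K$ contains boundedly many elements of $\Lambda$. Thus $\Lambda$ has at most linear growth, and is not $\Z^2$. Now apply Theorem \ref{thm:main}.
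\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $f$ and $g$ be the perturbations of $L_a$ and $L_b$. All elements of $\alpha'$ lie in $\mc Z_0$, and $\beta(g,\cdot)$ is uniformly close to $b$. Choose $\mf a$ to contain also the logarithm $H_b$ of the hyperbolic part of $b$.

Consider the eigenspace of $\ad H_0$ with eigenvalue $\lambda$. By the standard cone argument, the singular values of $\Ad\beta(g^j,x_0)$ on it have exponential growth rates close to the numbers $r(H_b)$, where $r$ runs over the weights of $\mf a$ with $r(H_0)=\lambda$.

Suppose that $\beta(\mc K_0,x_0)$ is bounded, and write $g^j\in f^{m_j}\mc K_0$. By \eqref{eq:slow}, all these singular values equal $e^{m_j(\lambda+O(\ve))}$ up to bounded factors. Then $m_j/j$ is bounded, and $H_b$ is close to a multiple of $H_0$. This is false when the perturbation is small enough. So Propositions \ref{prop:top} and \ref{prop:smooth} apply.
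\end{proof}

\end{document}
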